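\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cl}{Claim}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Minimizers of the spectral zeta function]{Existence and regularity of minimizers of the spectral zeta function on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s>1$ and every closed surface, we prove that the zeta function $\sum_k\lambda_k^{-s}$ of the Laplacian attains its minimum at unit area, both in each conformal class and among all metrics. The minimizers are smooth and have no conical points. They correspond to harmonic, respectively minimal, embeddings by eigenfunctions into infinite-dimensional ellipsoids. The main step is a regularity theorem: every measure that is critical for the zeta function has a smooth positive density. This solves an existence problem raised by Petrides.
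\end{abstract}

\maketitle

Let $\Sigma$ be a closed connected surface, orientable or not, and fix a real number $s>1$. If $g$ is a metric of unit area with non-zero Laplace eigenvalues $\lambda_1(g)\le\lambda_2(g)\le\cdots$, then by Weyl's law
$$\zeta(g)=\sum_{k\ge1}\lambda_k(g)^{-s}$$
is finite. We study the two variational problems
$$I(\Sigma,[g_0])=\inf_{g\in[g_0]}\zeta(g),\qquad I(\Sigma)=\inf_g\zeta(g),$$
where the metrics are smooth and have unit area.

Much is known when only finitely many eigenvalues are involved. After the works of Hersch \cite{hersch} and Nadirashvili \cite{nad}, maximizers of $\lambda_1$ were obtained in every conformal class in \cite{pe14}, and among all metrics in \cite{pe24,kps}, building on \cite{kkms}. Finite combinations, such as the partial sums $\zeta_j=\sum_{k\le j}\lambda_k^{-s}$, are treated in \cite{pe23,pe22,pe24}. Their critical metrics come from harmonic maps into finite-dimensional ellipsoids \cite{pe23,pt} and may have conical points. In \cite{pe25}, Petrides asks how these metrics behave as $j\to\infty$, with the aim of minimizing $\zeta$ itself. He proves $\eps$-regularity estimates that are uniform in the number of coordinates, and proposes to develop a regularity theory for critical points of infinite combinations.

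Among functionals of the whole spectrum, extremal metrics are known to exist for the determinant \cite{ops} and for the regularized value of the zeta function at $s=1$ \cite{mo96,ok}. In both cases an explicit conformal change formula leads to an equation of Liouville type. No such reduction is available for $s>1$. We refer to \cite{mo02} for related inequalities on spheres and to \cite{okh} for the Hessian of $\zeta$. Our main result solves both minimization problems.

\begin{theo}\label{theo:exist}
For every $s>1$ and every closed connected surface $\Sigma$:
\begin{enumerate}
\item in every conformal class, $I(\Sigma,[g_0])$ is attained by a smooth metric;
\item $I(\Sigma)$ is attained by a smooth metric.
\end{enumerate}
Moreover, $I(\Sigma,[g_0])<I(\Sp^2)$ if $\Sigma$ is not a sphere, and $I(\Sigma\#\Sigma')<I(\Sigma)$ for every closed connected surface $\Sigma'$ other than the sphere.
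\end{theo}

Since $\zeta\ge\lambda_1^{-s}$, flat or hyperbolic metrics with small $\lambda_1$ are not the conformal minimizers. The theorem rests on a regularity result for weak critical points. As in \cite{kok}, we define the eigenvalues of a probability measure $\mu$ on $(\Sigma,[g_0])$ by
$$\frac1{\lambda_k(\mu)}=\sup_{\substack{V\subset C^\infty(\Sigma)/\R\\ \dim V=k}}\ \min_{u\in V\setminus\{0\}}\frac{\Var_\mu(u)}{\int_\Sigma|\nabla u|^2},\qquad \Var_\mu(u)=\int u^2d\mu-\Big(\int u\,d\mu\Big)^2 .$$
We call $\mu$ \emph{admissible} if it is not a Dirac mass and $\zeta(\mu)=\sum_k\lambda_k(\mu)^{-s}$ is finite. It then has $L^2(\mu)$-orthonormal eigenfunctions $\phi_k\in H^1(\Sigma)$, and we set
$$W_\mu=\sum_{k\ge1}\lambda_k^{-s}\phi_k^2 .$$
We call $\mu$ \emph{critical} if $W_\mu\ge\zeta(\mu)$ almost everywhere for the area measure of $g_0$. This is the first order condition for minimizers, and we shall see that it is equivalent to $W_\mu$ being almost everywhere constant. In other words, the eigenmap
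\begin{equation}\label{eq:Phi}
\Phi=\zeta(\mu)^{-\frac12}\big(\lambda_k^{-\frac{s+1}2}\phi_k\big)_{k\ge1}\quad\text{takes values in}\quad\mathcal E_\Lambda=\Big\{x\in\ell^2:\ \sum_k\lambda_kx_k^2=1\Big\}.
\end{equation}
It is harmonic in the sense that $\Delta\Phi=(\Lambda\Phi)\mu$ coordinate by coordinate, with $\Lambda=\diag(\lambda_k)$.

\begin{theo}\label{theo:reg}
For every $s>1$, every critical measure has a smooth positive density. A sequence of critical metrics in $[g_0]$ with bounded $\zeta$ has a subsequence that converges either in $C^\infty$ to a critical metric, or weakly to a Dirac mass.
\end{theo}

In finite dimension one starts from the formula for the conformal factor, which here reads
\begin{equation}\label{eq:factor}
\rho=\frac{\sum_k\lambda_k^{-s}|\nabla\phi_k|^2}{\sum_k\lambda_k^{1-s}\phi_k^2}.
\end{equation}
For $1<s\le2$ both series diverge, even for a smooth metric, and the normal vector $\Lambda\Phi$ is not in $\ell^2$. This separates our problem from \cite{pe25}, where the unit normal must have small energy, and from the theory of maps into Hilbert spheres used for one eigenvalue in \cite{vin1,vin2}. What replaces \eqref{eq:factor} is a maximum principle for the nonlocal equation $\Delta W_\mu=0$. It comes from an elementary fact: the square of the Green function of $\Delta+V$, with $V>0$, is subharmonic away from its pole.

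Finally, we describe the limits of the minimizers of the partial sums.

\begin{theo}\label{theo:trunc}
Let $\mu_j$ be probability measures without atoms such that $\limsup\zeta_j(\mu_j)\le I(\Sigma,[g_0])$, for instance the area measures of minimizers of $\zeta_j$ in $[g_0]$. Up to a subsequence, and to conformal diffeomorphisms if $\Sigma=\Sp^2$, they converge weakly to the area measure of a smooth minimizer of $\zeta$ in $[g_0]$.
\end{theo}

Section \ref{sec:1} sets up the problem for measures and shows that every critical measure minimizes a penalized functional. Section \ref{sec:2} contains the a priori estimates and the proof of Theorem \ref{theo:reg}. In Section \ref{sec:3}, a single connected sum construction gives both strict inequalities of Theorem \ref{theo:exist}. They exclude bubbling and degeneration of the conformal class.

\section{The zeta function of a measure}\label{sec:1}

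We take $g_0$ of constant curvature and unit area. Its Laplacian is $\Delta=-\mathrm{div}\nabla$, its distance is $d$, its heat kernel is $p_t$, and $G$ is its Green function (or operator) with zero mean. Integrals and the words ``almost everywhere'' refer to its area measure unless we say otherwise. We write $\mu(f)=\int f d\mu$ and identify densities with measures. A \emph{smooth measure} is a probability measure with smooth positive density. The Schatten classes are denoted by $\cS_p$, see \cite{simon}.

We fix divergence-free vector fields $X_1,\dots,X_N$ that span every tangent plane, for instance Hamiltonian fields supported in disks. For $a\in\R^N$, let $\varphi_a$ be the time-one flow of $\sum a_iX_i$. It preserves area, and $a\mapsto\varphi_a(x)$ is a submersion near $a=0$.

\subsection{First variation}

Each $1/\lambda_k$, and hence $\zeta$, is lower semicontinuous for weak convergence. Assume that $\lambda_1(\mu)>0$ and that $\mu$ is not a Dirac mass. Logarithmic cut-off functions show that $\mu$ has no atoms. If $u$ vanishes on a set of mass $\delta$, then $\delta\mu(u^2)\le\Var_\mu(u)$. We apply this to $\chi_1u$ and $\chi_2u$, where $\chi_1+\chi_2=1$ and each $\chi_i$ vanishes on an open set of positive mass, and get
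\begin{equation}\label{eq:trace}
\mu(u^2)\le C\|u\|_{H^1}^2 .
\end{equation}
The constant is uniform along a sequence with $\lambda_1\ge c>0$ whose weak limit is not a Dirac mass. In particular, $H^1$ functions have traces in $L^2(\mu)$.

Let $\cM_\mu$ represent the form $\mu(u^2)$ on $H^1$, and let $T_\mu$ represent $\Var_\mu$ on $H=H^1/\R$, endowed with the Dirichlet product. Then $T_\mu$ is a quadratic polynomial function of $\cM_\mu$. If $\mu$ is admissible, both operators are in $\cS_s$ and $\zeta(\mu)=\Tr T_\mu^s$. We have $\Delta\phi_k=\lambda_k\phi_k\mu$ and $\mu(\phi_k)=0$, and the $\lambda_k^{-1/2}\phi_k$ form an orthonormal basis of $(\ker T_\mu)^\perp$.

\begin{cl}\label{cl:approx}
Every admissible $\mu$ is a weak limit of smooth measures $\mu_n$ with $\cM_{\mu_n}\to\cM_\mu$ in $\cS_s$. In particular $\zeta(\mu_n)\to\zeta(\mu)$ and $\zeta(\mu)\ge I(\Sigma,[g_0])$.
\end{cl}

\begin{proof}
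Set $U_au=u\circ\varphi_a$ on $H^1$. As $a\to0$ we have $\|U_a\|\to1$ and $U_a\to\mathrm{Id}$ weakly, so $U_a^*\to\mathrm{Id}$ strongly. Hence $\cM_{(\varphi_a)_*\mu}=U_a^*\cM_\mu U_a\to\cM_\mu$ in $\cS_s$. Take $\mu_n=(1-\frac1n)\int(\varphi_a)_*\mu\,\chi_n(a)da+\frac1n dv_{g_0}$, where the $\chi_n$ are mollifiers on $\R^N$.
\end{proof}

For nonnegative operators $T$ and $T+E$ in a bounded subset of $\cS_s$, the remainder $\mathcal R=\Tr(T+E)^s-\Tr T^s-s\Tr(T^{s-1}E)$ satisfies
\begin{equation}\label{eq:schatten}
c\Tr\big(T^{(s-2)_+}E^2\big)\le\mathcal R\le C\|E\|_{\cS_s}^{\min(s,2)},
\end{equation}
where $T^0=\mathrm{Id}$. The lower bound is Klein's inequality: expand in eigenbases of $T$ and $T+E$, and use $x^s-y^s-sy^{s-1}(x-y)\ge cy^{(s-2)_+}(x-y)^2$ for bounded $x,y\ge0$. For the upper bound, convexity gives $\mathcal R\le\|T+E\|_{\cS_s}^s+\|T-E\|_{\cS_s}^s-2\|T\|_{\cS_s}^s$. This is at most $C\|E\|_{\cS_s}^{\min(s,2)}$ by the uniform smoothness of $\cS_s$ \cite{bcl}.

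Let $\mu,\mu'$ be admissible, $\nu=\mu'-\mu$ and $E=T_{\mu'}-T_\mu$. For $v,w\in H^1$,
\begin{equation}\label{eq:E}
\langle Ev,w\rangle=\nu(vw)-\nu(v)\mu'(w)\qquad\text{if }\mu(v)=0 .
\end{equation}
Therefore, with the eigenfunctions of $\mu$,
\begin{equation}\label{eq:var}
\zeta(\mu')=\zeta(\mu)+s\,\nu(W_\mu)-s\sum_k\lambda_k^{-s}\nu(\phi_k)^2+\mathcal R .
\end{equation}
Here $\mu'(W_\mu)=\sum_k\lambda_k^{-s}\mu'(\phi_k^2)$ is a continuous linear function of $\cM_{\mu'}\in\cS_s$, by H\"older's inequality, and $\mu(W_\mu)=\zeta(\mu)$. Applying \eqref{eq:var} along segments from $\mu$ to smooth measures, we see that an admissible $\mu$ with $\zeta(\mu)=I(\Sigma,[g_0])$ is critical. By Claim \ref{cl:approx}, $\mu$ is also critical if $W_\mu$ is almost everywhere constant. The converse holds as well.

\begin{cl}\label{cl:const}
If $\mu$ is critical, then $W_\mu=\zeta(\mu)$ almost everywhere and $\mu$-almost everywhere.
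\end{cl}

\begin{proof}
We have $\mu'(W_\mu)\ge\mu(W_\mu)$ for all smooth $\mu'$, hence for all admissible $\mu'$. The choice $\mu'=f\mu$ with $f$ bounded gives $W_\mu=\zeta(\mu)$ $\mu$-almost everywhere. Let $\Psi=(\lambda_k^{-s/2}\phi_k)_{k\le n}$ and let $\Psi'$ be its projection onto the ball of radius $\zeta(\mu)^{1/2}$ in $\R^n$. The trace of $\Psi'-\Psi$ in $L^2(\mu)$ vanishes, so $\int\nabla\Psi\cdot\nabla(\Psi'-\Psi)=0$ by the eigenvalue equations. Since $|\nabla\Psi'|\le|\nabla\Psi|$, we get $\Psi'=\Psi$. Letting $n\to\infty$ gives $W_\mu\le\zeta(\mu)$ almost everywhere.
\end{proof}

\subsection{Critical measures as minimizers}

The norm $|\nu|_*=\|e^{-\Delta}\nu\|_{L^2}$ metrizes weak convergence of probability measures.

\begin{prop}\label{prop:min}
If $\mu$ is critical, there is $\kappa>0$ such that $\zeta(\mu')+\kappa|\mu'-\mu|_*^2\ge\zeta(\mu)$ for every probability measure $\mu'$.
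\end{prop}

\begin{proof}
The Dirac masses are at positive distance from $\mu$. If the statement fails, Claim \ref{cl:approx} thus gives smooth measures $\mu_j=\mu+\nu_j$ with $\zeta(\mu_j)+j|\nu_j|_*^2<\zeta(\mu)$. They converge weakly to $\mu$ and satisfy \eqref{eq:trace} uniformly. Set $t_j=\|\nu_j\|_{H^{-1}}>0$ and $E_j=T_{\mu_j}-T_\mu$. Since $\nu_j(W_\mu)=0$, \eqref{eq:var} gives
$$\mathcal R_j+j|\nu_j|_*^2\le s\sum_k\lambda_k^{-s}\nu_j(\phi_k)^2 .$$
By Bessel's inequality, $\sum_k\lambda_k^{-1}\nu_j(\phi_k)^2\le Ct_j^2$. Hence $|\nu_j|_*=o(t_j)$, so $\nu_j/t_j\rightharpoonup0$ in $H^{-1}$. It follows, using \eqref{eq:schatten}, that
\begin{equation}\label{eq:small}
\sum_k\lambda_k^{-r}\nu_j(\phi_k)^2=o(t_j^2)\ \text{ for all }r>1,\qquad \Tr\big(T_\mu^{(s-2)_+}E_j^2\big)=o(t_j^2).
\end{equation}
By \eqref{eq:E}, whenever $\mu(v)=0$,
\begin{equation}\label{eq:mult}
|\nu_j(vw)|\le C\big(\|E_jv\|_H+|\nu_j(v)|\big)\|w\|_{H^1}.
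\end{equation}
We deduce that $|\nu_j(w)|\le o(t_j)\|w\|_{H^1}$ uniformly in smooth $w$, which is a contradiction.

If $s\le2$, choose finitely many smooth $v_i$ with $\mu(v_i)=0$ and no common zero. Write $w=\sum_iv_i\cdot(v_iw/\sum_lv_l^2)$ and apply \eqref{eq:mult} and \eqref{eq:small}.

If $s>2$, Claim \ref{cl:const} gives $\zeta(\mu)\nu_j(w)=\sum_k\lambda_k^{-s}\nu_j(\phi_k\cdot\phi_kw)$, so that
$$\nu_j(w)^2\le C\Big(\sum_k\lambda_k^{1-s}\big(\|E_j\phi_k\|_H^2+\nu_j(\phi_k)^2\big)\Big)\Big(\sum_k\lambda_k^{-1-s}\|\phi_kw\|_{H^1}^2\Big).$$
The first factor is $o(t_j^2)$ by \eqref{eq:small}. The second is at most $C\|w\|_{H^1}^2$, by Claim \ref{cl:const}, \eqref{eq:trace} and the identity $\int|\nabla(\phi_kw)|^2=\lambda_k\mu(\phi_k^2w^2)+\int\phi_k^2|\nabla w|^2$.
\end{proof}

\section{Regularity of eigenmaps with infinitely many coordinates}\label{sec:2}

\subsection{Estimates on spectral sums}

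\begin{cl}\label{cl:bern}
Let $\rho\le M$ be a probability density and $u=\sum_{\lambda_k\le L}c_k\phi_k$ with $\sum c_k^2=1$. Then, for $0<\delta<1$,
$$\|\nabla u\|_{L^\infty}\le C\sqrt M\,L,\qquad\|u\|_{C^\delta}\le C_{M,\delta}L^{\frac{1+\delta}2},$$
where $C$ depends only on $g_0$ and on a lower bound for $\lambda_1(\rho)$.
\end{cl}

\begin{proof}
We have $\Delta u=\rho f$ with $f=\sum\lambda_kc_k\phi_k$, and $\|\nabla u\|_2\le L^{1/2}$, $\|f\|_{L^2(\rho)}\le L$, $\|\nabla f\|_2\le L^{3/2}$. Thus $\|u\|_{H^1}\le C_ML^{1/2}$ and $\|u\|_{H^2}\le C_ML$, and the second bound follows from $H^{1+\delta}\subset C^\delta$.

Let $B$ be the ball of center $x$ and radius $r=c(ML)^{-1/2}$, smaller than the injectivity radius. The local Green representation gives
$$|\nabla u(x)|\le\frac Cr\|\nabla u\|_2+C\int_B\frac{\rho|f|}{d(x,\cdot)} .$$
Let $\bar f$ be the $g_0$-mean of $f$ on $B$ and $m=\int_B\rho$. Poincar\'e's inequality gives $\sqrt m|\bar f|\le L+C\sqrt M\,rL^{3/2}\le CL$, and $\rho\le M$ gives $\int_B\rho/d\le C\sqrt{Mm}$. Finally
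$$\int_B\frac{\rho|f-\bar f|}d\le M\|f-\bar f\|_{L^4(B)}\|d^{-1}\|_{L^{4/3}(B)}\le CMrL^{3/2}.$$
Each contribution is at most $C\sqrt M\,L$.
\end{proof}

By duality we obtain the pointwise bounds
\begin{equation}\label{eq:weyl}
\sum_{\lambda_k\le L}|\nabla\phi_k|^2\le CML^2,\qquad\sum_{\lambda_k\le L}\phi_k^2\le C_{M,\delta}L^{1+\delta}.
\end{equation}
Summing over dyadic ranges of eigenvalues, we see that for $r>1$ the series
$$W_r=\sum_k\lambda_k^{-r}\phi_k^2,\qquad N_r=\sum_k\lambda_k^{-r-1}|\nabla\phi_k|^2$$
converge uniformly in $x$ and in $\rho\le M$. We write $W=W_s$. If $s>2$, then in the sense of distributions
\begin{equation}\label{eq:DeltaW}
\tfrac12\Delta W=\rho W_{s-1}-N_{s-1}.
\end{equation}
If $\rho_n\le M$ and $\rho_n\rightharpoonup\rho$, then $T_{\rho_n}\to T_\rho$ in norm by Rellich's theorem. With elliptic estimates, this gives along a subsequence, for a suitable eigenbasis of $\rho$,
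\begin{equation}\label{eq:conv}
\lambda_k(\rho_n)\to\lambda_k(\rho),\qquad\phi_k^n\to\phi_k\text{ in }C^1,\qquad W_r\text{ and }N_r\text{ converge uniformly}.
\end{equation}

Now let $\rho$ be any positive continuous function and $g_a=\varphi_a^*g_0$. Let $W_r(\rho,a)$ and $N_r(\rho,a)$ be the above series for the metric $\rho g_a$, with gradients measured by $g_a$. They are equivariant: $W_r(\rho\circ\varphi_a,a)=W_r(\rho,0)\circ\varphi_a$, and likewise for $N_r$. For $\tau\ge0$ we define operators on $L^2(dv_{g_0})$ by
\begin{equation}\label{eq:ops}
\Pi u=u-\frac{\int u\rho}{\int\rho},\qquad B=\rho\Pi,\qquad S_\tau=(\Delta_{g_a}+\tau B)^{-1},\qquad R_\tau=\Pi S_\tau\Pi^* .
\end{equation}
The inverse is taken on functions of zero mean and is extended by $0$ on constants. The kernel of $R_\tau$ is $\sum_{k\ge1}\phi_k(x)\phi_k(y)/(\lambda_k+\tau)$.

\begin{cl}\label{cl:smoothmap}
If $0<\delta<\min(1,r-1)$, then $W_r$ and $N_r$ are $C^\infty$ maps from $\{\rho\in C^0:\rho>0\}\times\R^N$ to $C^\delta$.
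\end{cl}

\begin{proof}
All bounds below are locally uniform in $(\rho,a)$. On functions of zero mean, $\Delta_{g_a}+\tau B\ge c(1+\tau)$. This operator is therefore an isomorphism onto $L^2$ from $H^2$ with the norm $\|u\|_{H^2}+\tau\|u\|_2$, uniformly in $\tau$. Its derivatives in $(\rho,a)$ are uniformly bounded between these spaces. So $R_\tau$ and each of its derivatives have norm $O((1+\tau)^{t/2-1})$ from $L^2$ to $H^t$, for $0\le t\le2$.

Fix an integer $l>r$ and set $P_\tau=(R_\tau\rho)^{l-1}R_\tau$. Then $\Delta_{g_a}P_\tau=\rho(1-\tau R_\tau\rho)(R_\tau\rho)^{l-2}R_\tau$. For $p=2/(1-\delta)$ we have $H^\delta\subset L^p$ and $W^{2,p}\subset C^{1,\delta}$. Hence $P_\tau$ and each of its derivatives satisfy
$$\|P_\tau\|_{L^2\to C^\delta}\le C(1+\tau)^{\frac{1+\delta}2-l},\qquad\|P_\tau\|_{L^2\to C^{1,\delta}}\le C(1+\tau)^{1+\frac\delta2-l}.$$
These are bounds for the kernel $x\mapsto P_\tau(x,\cdot)$ in $C^\delta(\Sigma,L^2)$ and $C^{1,\delta}(\Sigma,L^2)$. Up to numerical factors,
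$$W_r(x)=\int_0^\infty\tau^{2l-r-1}\|P_\tau(x,\cdot)\|^2_{L^2(\rho)}d\tau,\qquad N_r(x)=\int_0^\infty\tau^{2l-r-2}\|\nabla_xP_\tau(x,\cdot)\|^2_{L^2(\rho)}d\tau .$$
Since $\delta<r-1$, these integrals converge in $C^\delta$ with all their derivatives in $(\rho,a)$.
\end{proof}

The next claim is a form of Angenent's parameter trick \cite{ang}.

\begin{cl}\label{cl:param}
Let $\mathcal F$ be a $C^\infty$ map from a neighborhood of $(\rho,0)$ in $C^0\times\R^N$ to $C^\delta$, such that $\rho\circ\varphi_a=\mathcal F(\rho\circ\varphi_a,a)$ for $|a|\le a_0$. Then $\rho$ is smooth. If functions $\rho_n$ satisfy the same identities and converge uniformly to $\rho$, they converge in $C^\infty$.
\end{cl}

\begin{proof}
Let $J=e^{-t\Delta}$. For small $t$ the norm of $1-J:C^\delta\to C^0$ is small. So $(f,a)\mapsto(f-(1-J)\mathcal F(f,a),a)$ is a local diffeomorphism of $C^0\times\R^N$ at $(\rho,0)$. It sends $(\rho\circ\varphi_a,a)$ to $(J(\rho\circ\varphi_a),a)$, and $J(\rho\circ\varphi_a)=\int p_t(\cdot,\varphi_a^{-1}y)\rho(y)dy$ is smooth in $a$. Hence $a\mapsto\rho\circ\varphi_a\in C^0$ is smooth near $0$, and so is $\rho$. The same formula shows that the derivatives of $\rho_n\circ\varphi_a$ in $a$ converge.
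\end{proof}

\subsection{An approximating equation}

Let $\psi\ge0$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $0<\eps\le1$ set
$$\Theta_\eps(r)=\frac{r^s}s+\eps\int_r^\infty\psi(t/\eps)\frac{dt}t,\qquad\theta_\eps=\Theta_\eps' .$$
Then $\Theta_\eps\ge0$ is convex, $\Theta_\eps(0)=+\infty$, and $\theta_\eps:(0,\infty)\to\R$ is a diffeomorphism. We have $r^s-\eps\le r\theta_\eps(r)\le r^s$, and $\theta_\eps(r)=r^{s-1}$ for $r\ge\eps$. This power has the same homogeneity as $W$, which will matter for the gradient estimate. We consider the equation
\begin{equation}\label{eq:approx}
W_\rho+\eps\theta_\eps(\rho)+\eta=b,\qquad b\in\R,
\end{equation}
where the second term is absent if $\eps=0$.

\begin{prop}\label{prop:approx}
Every critical $\mu$ is the weak limit, as $\eps\to0$, of smooth measures $\rho_\eps$ with bounded $\zeta$ that solve \eqref{eq:approx} with $\eta=\eta_\eps\to0$ in $C^\infty$.
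\end{prop}

\begin{proof}
With $\kappa$ from Proposition \ref{prop:min}, minimize $\zeta(\rho)+2\kappa|\rho-\mu|_*^2+s\eps\int\Theta_\eps(\rho)$ over probability densities. A minimizer $\rho_\eps$ exists by weak compactness in $L^s$, and it is positive almost everywhere. By Claim \ref{cl:approx}, the minimum is at most $\zeta(\mu)+o(1)$. So $\zeta(\rho_\eps)$ is bounded, and $|\rho_\eps-\mu|_*\to0$ by Proposition \ref{prop:min}.

The variations $(1+tv)\rho_\eps$, with $v$ bounded and $\int v\rho_\eps=0$, change $\cM_{\rho_\eps}$ by $O(t)$ in $\cS_s$. By \eqref{eq:var} they give \eqref{eq:approx} almost everywhere, with $\eta_\eps=\frac{4\kappa}se^{-2\Delta}(\rho_\eps-\mu)$. Since $W\ge0$, the density $\rho_\eps$ is bounded. Then $W$ is continuous, and by \eqref{eq:approx} $\rho_\eps$ is continuous and positive. It is smooth by Claims \ref{cl:smoothmap} and \ref{cl:param}, applied to $\mathcal F(f,a)=\theta_\eps^{-1}\big(\eps^{-1}(b-\eta_\eps\circ\varphi_a-W_s(f,a))\big)$.
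\end{proof}

Theorem \ref{theo:reg} follows from Proposition \ref{prop:approx} and the next statement.

\begin{prop}\label{prop:compact}
Let $\rho_n$ be smooth measures with bounded $\zeta$ that solve \eqref{eq:approx}, with $0\le\eps_n\to0$ and $\eta_n\to0$ in $C^\infty$. Assume that $\rho_n\rightharpoonup\mu$ and that $\mu$ is not a Dirac mass. Then $\mu$ is smooth and critical. If $\eps_n=0$ and $\eta_n=0$, the convergence holds in $C^\infty$.
\end{prop}

The proof takes the rest of this section. We often omit the index $n$, and the constants $c,C>0$ do not depend on it. Notice that $\lambda_1(\rho_n)\ge c$ and that $\mu$ is admissible, hence has no atoms. By lower semicontinuity, $\zeta(\rho_n)\ge c$. Integrating \eqref{eq:approx} against $\rho_n$ gives
\begin{equation}\label{eq:b}
b_n=\zeta(\rho_n)+\eps_n\int\rho_n^s+o(1).
\end{equation}
Since $\theta_\eps$ is increasing, $W+\eta$ is minimal where $\rho$ is maximal, and maximal where $\rho$ is minimal. Hence
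\begin{equation}\label{eq:sign}
\Delta W\le o(1)\text{ at a maximum point of }\rho,\qquad\Delta W\ge-o(1)\text{ at a minimum point of }\rho .
\end{equation}

\subsection{A comparison principle}

For an operator $K$ with continuous kernel, let $\diag K(x)=K(x,x)$. This function is smooth if $K$ is pseudodifferential of order $-4$. For smooth $V>0$, let $\cG_V>0$ be the Green function of $\Delta+V$ and set $\fm_V=\diag(\cG_V-G)$.

\begin{cl}\label{cl:comp}
If $q$ is smooth and $|q|\le Cd(x_0,\cdot)^2$, then $U(x)=\int\cG_V(x,y)^2q(y)dy$ satisfies
\begin{equation}\label{eq:subh}
\Delta U(x_0)=-2\int\Big(|\nabla_x\cG_V(x_0,y)|^2+V(x_0)\cG_V(x_0,y)^2\Big)q(y)dy .
\end{equation}
Consequently, if $V_0\le V_1$ and $V_0(x_0)=V_1(x_0)$, then
\begin{equation}\label{eq:comp}
\Delta(\fm_{V_0}-\fm_{V_1})(x_0)\le-2V_0(x_0)\,(\fm_{V_0}-\fm_{V_1})(x_0)\le0 .
\end{equation}
\end{cl}

\begin{proof}
The function $U=\diag(\cG_Vq\cG_V)$ is smooth, and $|\nabla_x^j(\cG_V^2)|\le C_Vd^{-j-1/2}$ for $j\le2$. So we can differentiate once under the integral. In a difference quotient of $\nabla U$ at $x_0$ with step $t$, the region $d(x_0,y)\le2t$ contributes $O(t^{3/2})$, and dominated convergence applies outside it. Thus we can differentiate twice at $x_0$, and \eqref{eq:subh} follows from $\Delta_x\cG_V=-V(x)\cG_V$ for $x\ne y$. To get \eqref{eq:comp}, take $q=V_1-V_0\ge0$ in the identity $\fm_{V_0}-\fm_{V_1}=\int_0^1\diag(\cG_{V_0+tq}\,q\,\cG_{V_0+tq})dt$.
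\end{proof}

For $1<s\le2$, we have $\lambda^{1-s}=\int\frac{d\sigma(\tau)}{\lambda+\tau}$, where $\sigma$ is the positive measure on $[0,\infty)$ given by
$$d\sigma=\frac{\sin\pi(s-1)}\pi\,\tau^{1-s}d\tau\ \text{ if }s<2,\qquad\sigma=\delta_0\ \text{ if }s=2 .$$
In both cases $\sigma([0,1])>0$, and $\omega(\tau)=\log(2+\tau)/(1+\tau)$ is $\sigma$-integrable. Set
$$w_\tau=\sum_k\frac{\phi_k^2}{\lambda_k(\lambda_k+\tau)},\quad\hat w_\tau=\sum_k\frac{\phi_k^2}{(\lambda_k+\tau)^2},\quad\text{so that}\quad\int w_\tau d\sigma=W,\quad\int\hat w_\tau d\sigma=(s-1)W .$$
For a fixed smooth $\rho$, let $P_t(x)$ be the diagonal of the heat kernel of $\rho g_0$. Then $w_\tau=\int_0^\infty\frac{1-e^{-\tau t}}\tau(P_t-1)dt$ and $\hat w_\tau=\int_0^\infty te^{-\tau t}(P_t-1)dt$. The derivatives of $P_t$ in $x$ are bounded as $t\to0$, by the Minakshisundaram--Pleijel expansion, and decay exponentially as $t\to\infty$. So the derivatives of $w_\tau$ and $\hat w_\tau$ are $O_\rho(1/(1+\tau))$, and we may differentiate under $\int d\sigma$.

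For $\tau>0$ we have $\tau w_\tau=\diag(R_0-R_\tau)$, with kernels $R_\tau=\cG_{\tau\rho}-1/\tau$ and $R_0(x,y)=G(x,y)-G\rho(x)-G\rho(y)+\text{constant}$. Therefore
\begin{equation}\label{eq:w}
\tau\Delta w_\tau=2(1-\rho)-\Delta\fm_{\tau\rho}.
\end{equation}
The case $\rho=1$ shows that
\begin{equation}\label{eq:constV}
|\Delta\fm_\alpha|\le C\quad\text{for all constant potentials }\alpha>0 .
\end{equation}
For small $\tau$ we will use instead the identity
\begin{equation}\label{eq:smalltau}
\Delta(w_\tau-w_L)=2\sum_k\frac{(L-\tau)\,(\lambda_k\rho\phi_k^2-|\nabla\phi_k|^2)}{\lambda_k(\lambda_k+\tau)(\lambda_k+L)} .
\end{equation}

\subsection{Bounds on the conformal factor}

\begin{cl}\label{cl:upper}
The densities $\rho_n$ are uniformly bounded.
\end{cl}

\begin{proof}
Assume that $M=\max\rho_n=\rho_n(x_n)\to\infty$ along a subsequence. In normal coordinates at $x_n$, dilated by $\sqrt M$, the density becomes $\tilde\rho=\rho/M\le1$. Since $\mu$ has no atoms, $\tilde\rho\to0$ in $L^p_{loc}(\R^2)$ for all finite $p$.

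\medskip\noindent\textbf{Case 1: $s\le2$.} Set $\gamma_\tau=(\fm_{\tau\rho}-\fm_{\tau M})(x_n)\ge0$. By \eqref{eq:comp}, \eqref{eq:w} and \eqref{eq:constV},
$$\Delta w_\tau(x_n)\ge2M\gamma_\tau-CM/\tau .$$
We use this for $\tau\ge1$. For $\tau\le1$, \eqref{eq:smalltau} and \eqref{eq:weyl} give $\Delta w_\tau\ge\Delta w_1-2N_2\ge\Delta w_1-CM$. Integrating against $\sigma$ and using \eqref{eq:sign}, we obtain $\gamma_1\le C$. On the other hand,
$$\gamma_1=\int\cG_\rho(x_n,y)\cG_M(x_n,y)(M-\rho(y))dy .$$
After the dilation, both Green functions dominate the corresponding Dirichlet Green functions on a disk of any fixed radius $A$. Away from the pole, these converge to the Euclidean Dirichlet Green functions of $\Delta$ and of $\Delta+1$. Integrating over $1\le|y|\le2$ gives $\liminf\gamma_1\ge c\log(A/2)$ for all $A\ge3$, a contradiction.

\medskip\noindent\textbf{Case 2: $s>2$.} Since $W+\eta$ is minimal at $x_n$, we have $W(x_n)\le\zeta(\rho_n)+o(1)\le C$. Fix $L$. There are at most $CL^s$ eigenvalues $\lambda_k\le L$, and for them $\phi_k(x_n)$ is bounded. By Claim \ref{cl:bern}, the dilated eigenfunctions are uniformly Lipschitz. They have bounded energy and solve $\Delta\tilde\phi=\lambda_k\tilde\rho\tilde\phi$. So they subconverge in $C^1_{loc}$ to entire harmonic functions of finite energy, that is, to constants. Thus $|\nabla\phi_k(x_n)|^2=o(M)$. The other eigenvalues contribute at most $CML^{2-s}$ to $N_{s-1}$, by \eqref{eq:weyl}. Hence $N_{s-1}(x_n)=o(M)$, and \eqref{eq:DeltaW} and \eqref{eq:sign} give $W(x_n)\le CW_{s-1}(x_n)\to0$.

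We have $|\nabla\sqrt W|^2\le N_{s-1}\le CM$, and $b_n\ge c$ by \eqref{eq:b}. So $W\le b_n/4$ on a ball of center $x_n$ and radius $c'M^{-1/2}$. On this ball, \eqref{eq:approx} gives $\eps\rho^{s-1}\ge b_n/2$, whereas $\eps M^{s-1}\le2b_n$. Therefore $\tilde\rho^{s-1}\ge1/4$ on a fixed disk, a contradiction.
\end{proof}

So $\mu$ has a bounded density and \eqref{eq:conv} applies. In particular $\zeta(\rho_n)=\int W_{\rho_n}\rho_n\to\zeta(\mu)$. By \eqref{eq:approx} and \eqref{eq:b}, $W_{\rho_n}\ge\zeta(\rho_n)-o(1)$. Hence $\mu$ is critical, and the continuous function $W_\mu$ is constant by Claim \ref{cl:const}.

\begin{cl}\label{cl:lower}
The densities $\rho_n$ are uniformly bounded below by a positive constant.
\end{cl}

\begin{proof}
\textbf{Step 1: the eigenfunctions of $\mu$ have no common critical point.} Let $x$ be such a point, and assume first that $x\in\supp\mu$. With $\Gamma=\nabla_xG(x,\cdot)\in L^{3/2}$, we have $\nabla\phi_k(x)=\lambda_k\mu(\Gamma\phi_k)$. The continuous linear map $u\mapsto\mu(\Gamma(u-\mu(u)))$ on $H$ vanishes on every $\phi_k$ and on $\ker T_\mu$, hence on $H$. So $\Gamma$ is $\mu$-almost everywhere constant. This is impossible because $|\Gamma(y)|\to\infty$ as $y\to x$.

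It remains to see that $\supp\mu=\Sigma$. Outside the support, the $\phi_k$ are harmonic and $\sum\lambda_k^{-s}\phi_k^2$ is constant, so all the $\nabla\phi_k$ vanish. If this open set were not empty, they would also vanish at a point of its boundary, which we have just excluded.

\medskip\noindent\textbf{Step 2: conclusion.} Assume that $\min\rho_n=\rho_n(x_n)\to0$ and $x_n\to x$ along a subsequence. If $s>2$, then $N_{s-1}(x_n)\to0$ by \eqref{eq:DeltaW} and \eqref{eq:sign}, which contradicts Step 1.

If $s\le2$, we apply \eqref{eq:comp} with $V_0=\tau\rho(x_n)$ and $V_1=\tau\rho$. With \eqref{eq:w} and \eqref{eq:constV}, it gives $\Delta w_\tau(x_n)\le C/\tau$. Fix $L\ge1$, use this bound for $\tau\ge L$, and use \eqref{eq:smalltau} for $\tau<L$. By \eqref{eq:sign},
$$2\sum_k\beta_L(\lambda_k)|\nabla\phi_k(x_n)|^2\le C\int\frac{d\sigma(\tau)}{\max(\tau,L)}+C_L\,\rho_n(x_n)+o(1),$$
where $\beta_L(\lambda)=\int_{[0,L]}\frac{(L-\tau)d\sigma(\tau)}{\lambda(\lambda+\tau)(\lambda+L)}\ge\beta_1(\lambda)>0$. Letting $n\to\infty$ and then $L\to\infty$, we contradict Step 1 again.
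\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact} for $s>2$]
By \eqref{eq:DeltaW}, the density of $\mu$ is $N_{s-1}/W_{s-1}$. It is continuous, and positive by Claim \ref{cl:lower}. It is smooth by Claims \ref{cl:smoothmap} and \ref{cl:param} with $\mathcal F=N_{s-1}/W_{s-1}$. If $\eps_n=0$ and $\eta_n=0$, the same formula holds for $\rho_n$. Then $\rho_n$ converges uniformly by \eqref{eq:conv}, and smoothly by Claim \ref{cl:param}.
\end{proof}

\subsection{Gradient estimate for $1<s\le2$}

From now on $s\le2$, $c\le\rho\le C$, and $n$ is so large that \eqref{eq:approx} reads
\begin{equation}\label{eq:final}
W+\eps\rho^{s-1}+\eta=b .
\end{equation}
Given a divergence-free field $X$ and an operator $K$, we write $K^{(j)}$ for the $j$-fold commutator $[X,[X,\dots[X,K]]]$. Conjugation by the flow of $X$ shows that $X\diag K=\diag K^{(1)}$. It also shows that $\Delta^{(j)}=-\mathrm{div}(A_j\nabla\,\cdot)$ for smooth symmetric tensors $A_j$, which vanish on any open set where $X$ is a Killing field.

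\begin{cl}\label{cl:lip}
The densities $\rho_n$ are uniformly Lipschitz.
\end{cl}

\begin{proof}
Let $P=\max|\nabla\log\rho|$ be attained at $x_0$. We may assume that $P$ is large, and we write $d=d(x_0,\cdot)$. Since $g_0$ has constant curvature, there is a Killing field $X$ near $x_0$ with $X(x_0)=P^{-1}\nabla\log\rho(x_0)$ and $\nabla X(x_0)=0$. Cutting off its Hamiltonian, we get a global divergence-free field, with uniform $C^k$ bounds, that is Killing on a ball $B(x_0,r_0)$ of fixed radius. Set $v=X\log\rho$. Then $v\le P(1+C_0d^2)$ with equality at $x_0$, so
\begin{equation}\label{eq:v}
v(x_0)=P,\qquad\nabla v(x_0)=0,\qquad\Delta v(x_0)\ge-CP .
\end{equation}
We estimate in two ways the $\sigma$-integral of
$$D_\tau=(X\Delta w_\tau-P\Delta\hat w_\tau)(x_0).$$

\noindent\textbf{Step 1: upper bound.} Near $x_0$, $X$ commutes with $\Delta$. By \eqref{eq:v}, at $x_0$,
$$X\Delta\rho^{s-1}=(s-1)\Delta(\rho^{s-1}v)=(s-1)\big(P\Delta\rho^{s-1}+\rho^{s-1}\Delta v\big).$$
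With \eqref{eq:final}, the terms containing $\Delta\rho^{s-1}$ cancel and
\begin{equation}\label{eq:Dup}
\int D_\tau d\sigma=\big(X\Delta W-(s-1)P\Delta W\big)(x_0)=-\eps(s-1)(\rho^{s-1}\Delta v)(x_0)+O(P)\le CP .
\end{equation}

\noindent\textbf{Step 2: lower bound for $\tau\ge1$.} Write $\cG=\cG_{\tau\rho}$. The maximum principle gives $\cG\le\cG_{c\tau}$. By the Gaussian bound on $p_t$ and interior gradient estimates in each variable, for $i,j\in\{0,1\}$,
\begin{equation}\label{eq:green}
|\nabla_x^i\nabla_y^j\cG(x_0,y)|\le Cd^{-i-j}e^{-c\sqrt\tau d}\log\Big(2+\frac1{\sqrt\tau d}\Big).
\end{equation}
We have $\cG^{(1)}=-\cG(\Delta^{(1)}+\tau v\rho)\cG$ and $G^{(1)}=-G\Delta^{(1)}G$. So, for $x$ near $x_0$,
$$X\fm_{\tau\rho}(x)=-\tau\int\cG(x,\cdot)^2v\rho-\int A_1(\nabla_y\cG,\nabla_y\cG)+\int A_1(\nabla_yG,\nabla_yG).$$
Since $A_1=0$ on $B(x_0,r_0)$, the Laplacians of the last two terms at $x_0$ are $O(1)$, by \eqref{eq:green} and $\Delta_x\cG=-\tau\rho(x)\cG$. In the first term we write $v=P-(P-v)$ and use $\int\cG(x,\cdot)^2\rho=\hat w_\tau(x)+\tau^{-2}$. Then \eqref{eq:w} and \eqref{eq:subh} give
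$$D_\tau=\int J_\tau\,(P-v)\rho+O(P/\tau),\qquad J_\tau=2|\nabla_x\cG(x_0,\cdot)|^2+2\tau\rho(x_0)\cG(x_0,\cdot)^2 .$$
By \eqref{eq:green}, $\int J_\tau d^2\le C/\tau$. Hence
\begin{equation}\label{eq:Dlow}
D_\tau\ge\int J_\tau\,\big(P(1+C_0d^2)-v\big)\rho-\frac{CP}\tau\ge-\frac{CP}\tau .
\end{equation}

\noindent\textbf{Step 3: a logarithmic gain for $\tau\le1$.} The function $\Delta_x(\cG_\rho-G)=1-\rho\cG_\rho$ is bounded in $L^4$, so $\nabla_x(\cG_\rho-G)$ is bounded. Thus $J_1\ge cd^{-2}$ for $d\le r_1$, with $r_1>0$ uniform. Let $\Omega=\{1/P<d<r_1\}$. Since $\log\rho$ is bounded, an integration by parts gives $|\int_\Omega d^{-2}v|\le CP$. By \eqref{eq:Dlow},
$$D_1\ge c\int_\Omega d^{-2}(P-v)-CP\ge cP\log P-CP .$$

For $\tau\le1$, both $w_\tau-w_1$ and $\hat w_\tau-\hat w_1$ have the form $\sum_kO(\lambda_k^{-3})\phi_k^2$. For $u$ and $f$ as in the proof of Claim \ref{cl:bern}, Schauder's estimate gives $\|\nabla^2u\|_\infty\le C\|\rho f\|_{C^\delta}\le CPL^{(3+\delta)/2}$. With \eqref{eq:weyl} and the Cauchy--Schwarz inequality, this yields
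$$\sum_{\lambda_k\le L}\big(P|\Delta(\phi_k^2)|+|\nabla\Delta(\phi_k^2)|\big)\le CPL^{\frac{5+\delta}2}.$$
As $\frac{5+\delta}2<3$, dyadic summation gives $|D_\tau-D_1|\le CP$ for $\tau\le1$.

Altogether, $\int D_\tau d\sigma\ge c\,\sigma([0,1])P\log P-CP$. Comparing with \eqref{eq:Dup}, we get $P\le C$.
\end{proof}

\subsection{Higher derivatives for $1<s\le2$}

\begin{proof}[Proof of Proposition \ref{prop:compact} for $s\le2$]
It suffices to bound $Q=\|\rho\|_{H^{m-1}}\ge1$ for each odd $m\ge3$. Let $X$ be one of the fields $X_i$ and $h=X^m\rho$, so that $\|h\|_{H^{-1}}\le CQ$. We use the operators \eqref{eq:ops} with $a=0$, so that $S_0=G$ and $B=\rho-\rho\otimes\rho$. Set $K_\tau=S_0BS_\tau=(S_0-S_\tau)/\tau$. Then $w_\tau=\diag(\Pi K_\tau\Pi^*)=\diag K_\tau-2K_\tau\rho+\text{constant}$, and
\begin{equation}\label{eq:test}
\int hX^mw_\tau=\Tr\big(hK_\tau^{(m)}\big)-2\int hX^m(K_\tau\rho).
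\end{equation}
The estimates below are proved for $\tau>0$ and extend to $\tau=0$ by continuity. For an operator $D$ we write $[D]_p=\|S_\tau^{1/2}DS_\tau^{1/2}\|_{\cS_p}$. Functions act by multiplication.

\medskip\noindent\textbf{Step 1: Schatten bounds.} As operators, $S_\tau\le C\cG_{1+\tau}$. The kernels $\cG_\alpha$ are positive, so Schur's test gives
$$\Tr(\cG_\alpha f\cG_\beta f)\le\|f\|_2^2\,\sup_x\int_0^\infty\!\!\int_0^\infty e^{-\alpha t-\beta t'}p_{t+t'}(x,x)\,dt\,dt' .$$
Since $p_t(x,x)\le C(1+1/t)$, we obtain
\begin{equation}\label{eq:kss}
\|S_0^{1/2}fS_\tau^{1/2}\|_{\cS_2}^2\le C\omega(\tau)\|f\|_2^2,\qquad[f]_p\le C(1+\tau)^{\frac1p-1}\|f\|_p\quad(2\le p\le\infty),
\end{equation}
the second bound by interpolation between $p=2$ and $p=\infty$. Also $[f\otimes f']_p\le C(1+\tau)^{-1}\|f\|_2\|f'\|_2$. Now $B^{(j)}=X^j\rho-\sum_i\binom jiX^i\rho\otimes X^{j-i}\rho$, and $\|\rho\|_{H^i}\|\rho\|_{H^{j-i}}\le C\|\rho\|_{H^j}$. Hence
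\begin{equation}\label{eq:Bj}
[B^{(j)}]_p\le C(1+\tau)^{\frac1p-1}\|\rho\|_{W^{j,p}},\qquad[\Delta^{(j)}]_\infty\le C .
\end{equation}
Moreover
\begin{equation}\label{eq:Bm}
[B^{(m)}-h]_2\le C(1+\tau)^{-1/2}Q .
\end{equation}
Indeed, for $i\in\{0,m\}$ we use $\|S_\tau^{1/2}h\|_2\le C\|h\|_{H^{-1}}$. For $0<i<m$ we use $\|\rho\|_{H^i}\|\rho\|_{H^{m-i}}\le C\|\rho\|_{H^1}Q$ and Claim \ref{cl:lip}.

\medskip\noindent\textbf{Step 2: we prove that} $\Tr(hK_\tau^{(m)})\ge\frac12[h]_2^2-C\omega(\tau)Q^2$.

By Leibniz's rule, $S_\tau^{(m)}$ is a linear combination of words $S_\tau D_1S_\tau\cdots D_kS_\tau$. Each letter $D_i$ is some $\Delta^{(j)}$ or $\tau B^{(j)}$, and the orders $j\ge1$ add up to $m$. We distinguish three kinds of words.

The word with the single letter $\tau B^{(m)}$ contributes $S_\tau B^{(m)}S_\tau$ to $K_\tau^{(m)}$. By \eqref{eq:Bm}, its pairing with $h$ is at least $[h]_2^2-C(1+\tau)^{-1/2}Q[h]_2$.

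Consider any other word that contains letters $\tau B^{(j_1)},\dots,\tau B^{(j_l)}$ with $l\ge1$. Then $\sum(j_i-1)\le m-2$. The exponents $p_i=2(m-2)/(j_i-1)\in[2,\infty]$ satisfy $\sum1/p_i\le1/2$. The Gagliardo--Nirenberg inequality and Claim \ref{cl:lip} give
\begin{equation}\label{eq:GN}
\prod_i\|\rho\|_{W^{j_i,p_i}}\le C\prod_iQ^{2/p_i}\le CQ .
\end{equation}
This remains true if we decrease $p_1$ so that $\sum1/p_i=1/2$. By \eqref{eq:Bj} and H\"older's inequality, the word contributes at most $C\tau^{l-1}(1+\tau)^{1/2-l}Q[h]_2\le C(1+\tau)^{-1/2}Q[h]_2$.

The remaining words contain only letters $\Delta^{(j)}$. We subtract them from the corresponding words of $S_0^{(m)}$ and telescope. They contribute a linear combination $Y$ of products
$$S_0D_1\cdots S_0D_i\,(S_0BS_\tau)\,D_{i+1}S_\tau\cdots D_kS_\tau .$$
Integration by parts gives $\Tr(hY)=-\Tr((X^{m-1}\rho)Y^{(1)})$. By Claim \ref{cl:lip}, $[\tau B^{(1)}]_\infty\le C$. So each term of $Y^{(1)}$ has the form $S_0^{1/2}F(S_0^{1/2}\tilde BS_\tau^{1/2})F'S_\tau^{1/2}$, with $F,F'$ uniformly bounded and $\tilde B\in\{B,B^{(1)}\}$. Two applications of the first bound in \eqref{eq:kss} give $|\Tr(hY)|\le C\omega(\tau)Q$. Young's inequality completes Step 2.

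\medskip\noindent\textbf{Step 3: we prove that} $\|K_\tau\rho\|_{H^{m+1}}\le CQ/(1+\tau)$.

We have $K_\tau\rho=G(\rho u)$, where $u=\Pi S_\tau\rho$ solves $\Delta u+\tau\rho u=\rho-1$ and $\int\rho u=0$. Then $\|u\|_\infty\le C/(1+\tau)$, by the maximum principle if $\tau\ge1$ and by the $H^2$ estimate otherwise. With $D=\Delta^{(m-1)/2}$,
$$(\Delta+\tau\rho)Du=D\rho-\tau[D,\rho]u,\qquad\|[D,\rho]u\|_2\le C\big(\|u\|_{H^{m-2}}+Q\|u\|_\infty\big),$$
by Moser's commutator estimate and Claim \ref{cl:lip}. Since $Du$ has zero mean, testing with $Du$ gives $\|Du\|_2\le CQ/(1+\tau)+C\|u\|_{H^{m-2}}$. By interpolation, $\|u\|_{H^{m-1}}\le CQ/(1+\tau)$. The same bound follows for $\rho u$, and Step 3 is proved.

\medskip\noindent\textbf{Step 4: conclusion.} For $\tau\le1$ we have $S_\tau\ge cG$. Integrating \eqref{eq:test} against $\sigma$, we obtain
$$\int hX^mW\ge c\|G^{1/2}hG^{1/2}\|_{\cS_2}^2-CQ^2 .$$
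By \eqref{eq:GN}, $\|X^m\rho^{s-1}-(s-1)\rho^{s-2}h\|_2\le CQ$, so $\int hX^m\rho^{s-1}\ge-CQ^2$. Equation \eqref{eq:final} then gives $\|G^{1/2}hG^{1/2}\|_{\cS_2}\le CQ$.

This norm is strictly stronger than the $H^{-1}$ norm. Let $(\ell_j,e_j)_{j\ge1}$ be the non-zero eigenvalues and the eigenfunctions of $g_0$. The commutator $[G^{1/2},e_j]$ has order $-2$, so for every $J$,
$$\|G^{1/2}hG^{1/2}\|_{\cS_2}^2=\sum_j\frac{\|G^{1/2}(e_jh)\|_2^2}{\ell_j}\ge\frac12\int\Big(\sum_{j\le J}\frac{e_j^2}{\ell_j}\Big)(G^{1/2}h)^2-C_J\|h\|_{H^{-2}}^2 .$$
The series $\sum_je_j(x)^2/\ell_j=\int_0^\infty(p_t(x,x)-1)dt$ diverges at every point, hence uniformly by Dini's theorem. So for every $\delta>0$ we have $\|X_i^m\rho\|_{H^{-1}}\le\delta Q+C_\delta\|\rho\|_{H^{m-2}}$ for all $i$. Since $\sum_iX_i^{2m}$ is elliptic,
$$Q\le C\sum_i\|X_i^m\rho\|_{H^{-1}}+C\|\rho\|_{H^{m-2}} .$$
Taking $\delta$ small gives $Q\le C\|\rho\|_{H^{m-2}}$, and then $Q\le C$ by interpolation.
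\end{proof}

This completes the proof of Theorem \ref{theo:reg}.

\section{Existence of minimizers}\label{sec:3}

\subsection{Connected sums decrease the zeta function}

For $\lambda_1$, the analogous strict inequalities are proved in \cite{pe14,pe24,kps}. Here the differentiability of $\zeta$ allows a direct expansion. The sign comes from the Robin function, which also governs the case $s=1$ in \cite{ok}.

\begin{prop}\label{prop:sum}
Let $\mu$ be a smooth critical measure on $(\Sigma_1,[g_0])$, and let $\Sigma_2$ be a closed connected surface other than the sphere. Then $I(\Sigma_1\#\Sigma_2)<\zeta(\mu)$. If $\Sigma_1=\Sp^2$, then $I(\Sigma_2,[g_2])<\zeta(\mu)$ for every conformal class $[g_2]$.
\end{prop}

\begin{proof}
Fix $p\in\Sigma_1$ and an isothermal coordinate $z$ centered at $p$, defined for $|z|\le1$. We take it stereographic if $\Sigma_1=\Sp^2$. We write $\mathbb D_r=\{|z|<r\}$, and derivatives near $p$ are taken in this coordinate.

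\medskip\noindent\textbf{Step 1: removing the mass of a disk.} Let $\mu_r$ be the restriction of $\mu$ to $\Sigma_1\setminus\mathbb D_r$, normalized to mass one. Consider the form $\int_{\mathbb D_r}u^2d\mu$ on $H^1$. Its first eigenvalue is $O(r^{2-\delta})$ for every $\delta>0$, by Sobolev's inequality. Its $(k+1)$-th eigenvalue is at most $Cr^2/k$, by comparison with the Neumann spectrum of $\mathbb D_r$. Hence $\|T_{\mu_r}-T_\mu\|_{\cS_s}=O(r^{2-\delta})$. Since $W_\mu$ is constant and $s>1$, \eqref{eq:var} and \eqref{eq:schatten} give
\begin{equation}\label{eq:remove}
\zeta(\mu_r)\le\zeta(\mu)+o(r^2).
\end{equation}
Let $\mathsf N_r=\sum_k\lambda_k^{-1-s}\nabla\phi_k(p)\otimes\nabla\phi_k(p)$, computed for $\mu_r$. By \eqref{eq:weyl} and \eqref{eq:conv}, $\mathsf N_r$ converges to the corresponding matrix $\mathsf N$ of $\mu$. Step 1 of Claim \ref{cl:lower} shows that $\Tr\mathsf N>0$.

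\medskip\noindent\textbf{Step 2: choice of a point of $\Sigma_2$.} Normalize $g_2$ to have unit area and constant curvature $2\pi\chi(\Sigma_2)$. In an isothermal chart, $g_2=e^{2\phi}|dw|^2$ and the Green function is $G_2(x,w)=-\frac1{2\pi}\log|x-w|+\mathcal H(x,w)$, with $\mathcal H$ smooth and symmetric. The Robin function $R(x)=\mathcal H(x,x)+\phi(x)/2\pi$ is globally defined. Let $\mathsf A=2\pi(\partial_{x_i}\partial_{w_j}\mathcal H)(x,x)$, a symmetric matrix, and $\Delta_e=\partial_1^2+\partial_2^2$. In each variable $\Delta_e\mathcal H=e^{2\phi}$, and $\Delta_e\phi=-2\pi\chi(\Sigma_2)e^{2\phi}$. Therefore
$$\Delta_eR=(2-\chi(\Sigma_2))e^{2\phi}+\frac1\pi\Tr\mathsf A .$$
At a maximum point $q$ of $R$, we get $\Tr\mathsf A<0$. We center the chart at $q$ and scale it to contain $|w|\le2$. A quarter turn of the chart replaces $\mathsf A$ by $(\Tr\mathsf A)\mathrm{Id}-\mathsf A$. So we may assume that
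\begin{equation}\label{eq:AN}
\Tr(\mathsf A\mathsf N)<0 .
\end{equation}
Set $y=w/|w|^2$. For $\xi\in\R^2$, the function $h_\xi=2\pi\,\xi\cdot\nabla_xG_2(q,\cdot)$ is harmonic on $\Sigma_2\setminus\{q\}$. After subtracting a constant,
$$h_\xi=\xi\cdot y+k_\xi(y),\qquad k_\xi(y)=\frac{\mathsf A\xi\cdot y}{|y|^2}+O\big(|\xi||y|^{-2}\big).$$
Let $\Sigma_\eps$ be the conformal connected sum obtained by gluing $\Sigma_1\setminus\mathbb D_\eps$ to $\Sigma_2\setminus\{|w|<1\}$ through $z=\eps y$. If $\Sigma_1=\Sp^2$, it is conformally equivalent to $(\Sigma_2,[g_2])$. We take $r=A\eps$, where $A\ge8$ is a constant to be chosen, and view $\mu_r$ also as a measure on $\Sigma_\eps$.

\medskip\noindent\textbf{Step 3: expansion of the Green operator.} For $f\in L^2(\mu_r)$ of zero mean, let $u$ solve $\Delta u=f\mu_r$ on $\Sigma_1$ with $u(p)=0$. The eigenvalues of the quadratic form $\mathcal T(f)=\mu_r(fu)$ are the $1/\lambda_k(\mu_r)$. Define $\mathcal T_\eps$ in the same way on $\Sigma_\eps$. The function $u$ is harmonic in $\mathbb D_r$. We write $u=\xi\cdot z+u_2$ there, with $\xi=\nabla u(p)$, and set $m=\sup_{\mathbb D_{2\eps}}|\nabla^2u|$. We claim that
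\begin{equation}\label{eq:exp}
\big|\mathcal T_\eps(f)-\mathcal T(f)-2\pi\eps^2\mathsf A\xi\cdot\xi\big|\le C\big(\eps^3|\xi|m+\eps^4m^2+\eps^4|\xi|^2\big).
\end{equation}

Let $\chi$ be a smooth function equal to $0$ near $(-\infty,1]$ and to $1$ near $[2,\infty)$. Set $k=(1-\chi(2|z|))\,\eps k_\xi(z/\eps)$, and define on $\Sigma_\eps$
$$\tilde u=u+k\ \text{ on }\Sigma_1\setminus\mathbb D_{2\eps},\qquad\tilde u=\eps h_\xi+\chi(|z|/\eps)u_2\ \text{ on the rest of }\Sigma_\eps .$$
The two formulas agree near $|z|=2\eps$. As measures, $\Delta\tilde u=f\mu_r+e_1+e_2$. Here $e_1$ is supported in $\{\eps\le|z|\le2\eps\}$ with Euclidean density $O(m)$, and $e_2$ is supported in $\{\frac12\le|z|\le1\}$ with density $O(\eps^2|\xi|)$. Both have zero mass, because $u_2$ and $k_\xi$ have zero flux through circles. By Poincar\'e's inequality on these annuli, the norm of $e=e_1+e_2$ dual to the Dirichlet norm satisfies $\|e\|\le C\eps^2(m+|\xi|)$. The difference between $\tilde u$ and the exact solution has energy $\|e\|^2$. Expanding this energy gives
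$$\mathcal T_\eps(f)=\mu_r(f\tilde u)-e(\tilde u)+\|e\|^2 .$$
We have $|e_1(\tilde u)|\le C\eps^2m(\eps|\xi|+\eps^2m)$ and $|e_2(k)|\le C\eps^4|\xi|^2$. Apart from $\mathcal T(f)$, what remains is $\mu_r(fk)-e_2(u)$. By Green's formula on $\Sigma_1\setminus\mathbb D_{2\eps}$, it equals
$$\int_{|z|=2\eps}\big(k\,\partial_{|z|}u-u\,\partial_{|z|}k\big)=2\pi\eps^2\mathsf A\xi\cdot\xi+O(\eps^3|\xi|m),$$
since the higher Fourier modes of $k$ are orthogonal to linear functions. This proves \eqref{eq:exp}.

\medskip\noindent\textbf{Step 4: conclusion.} By the mean value inequality, $m^2\le\mathcal Q(f):=Cr^{-2}\int_{\mathbb D_{r/2}}|\nabla^2u|^2$. Since $|\nabla_x^jG|\le Cd^{-j}$ for $j=1,2$, the quadratic forms $\mathcal Q$ and $f\mapsto|\xi|^2$ have traces $O(r^{-2})$ and $O(|\log r|)$. Given $\delta>0$, \eqref{eq:exp} shows that for small $\eps$,
$$\mathcal T_\eps\le\mathcal T+E,\qquad E(f)=\eps^2(2\pi\mathsf A+\delta)\xi\cdot\xi+C_\delta\eps^4\mathcal Q(f),$$
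and $\|E\|_{\cS_1}=O(\eps^2|\log\eps|)$. For $f=\phi_k$ we have $\xi=\nabla\phi_k(p)/\lambda_k$. The min-max principle, \eqref{eq:schatten} and \eqref{eq:remove} now give
$$\zeta(\Sigma_\eps,\mu_r)\le\Tr(\mathcal T+E)^s\le\zeta(\mu)+s\eps^2\Big(2\pi\Tr(\mathsf A\mathsf N)+\delta\Tr\mathsf N+\frac{C'_\delta}{A^2}\Big)+o(\eps^2),$$
with $C'_\delta$ independent of $A$. We choose $\delta$ small, then $A$ large, then $\eps$ small. By \eqref{eq:AN}, $\zeta(\Sigma_\eps,\mu_r)<\zeta(\mu)$. Claim \ref{cl:approx} on $\Sigma_\eps$ ends the proof.
\end{proof}

\subsection{Limits of sequences with a spectral gap}

\begin{prop}\label{prop:limit}
Let $\mu_n$ be probability measures without atoms on $(\Sigma,[h_n])$, with $\lambda_1(\mu_n)\ge c>0$. Up to a subsequence, there are a decomposition $\Sigma\simeq\Sigma_1\#\Sigma_2$, a conformal class on $\Sigma_1$, and a probability measure $\mu$ on $\Sigma_1$, not a Dirac mass, such that
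$$\lambda_k(\mu)\ge\limsup_n\lambda_k(\mu_n)\qquad\text{for all }k .$$
If $[h_n]$ is fixed and $\mu_n$ converges to a Dirac mass, then $\Sigma_1=\Sp^2$.
\end{prop}

\begin{proof}
We take $h_n$ of constant curvature and unit area. A ball $B(x,r)$ is called \emph{small} if $r\le\mathrm{inj}_{h_n}(x)$.

\medskip\noindent\textbf{Step 1: along a subsequence, some small ball has mass at least $\delta>0$.} We use the thick-thin decomposition (see \cite{buser}; it is elementary when the curvature is nonnegative). The surface is covered by a bounded number of small balls and collars. Each collar is conformal to $(-L,L)\times\Sp^1$, with $L$ an integer, or to its quotient by $(t,\theta)\mapsto(-t,\theta+\pi)$. Each slice $\{j\le|t|<j+1\}$ is covered by a bounded number of small balls. The bounds depend only on $\Sigma$.

Assume that the masses of small balls tend uniformly to $0$. Along a subsequence, the mass of some collar tends to $m>0$, while the masses $m_j$ of its slices tend uniformly to $0$. Let $F$ be piecewise affine with $F(L)=0$ and $F(j)-F(j+1)=m_j$. Let $u=F(|t|)$ on the collar and $u=0$ elsewhere. Its energy is at most $4\pi\sum m_j^2\to0$. The image under $u$ of the restriction of $\mu_n$ to the collar converges to Lebesgue measure on $[0,m]$. So $\Var_{\mu_n}(u)$ is bounded below, which contradicts $\lambda_1\ge c$.

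\medskip\noindent\textbf{Step 2: the limit.} We may assume $\delta\le1/2$. Among the small balls of mass at least $\delta$, choose $B(x_n,r_n)$ with radius at most twice the infimum. The pointed surfaces $(\Sigma,r_n^{-2}h_n,x_n)$ have bounded constant curvature and injectivity radius at least $1$ at $x_n$. They subconverge smoothly to a complete connected surface $(Y,x_\infty)$ of constant curvature, which is flat or has finite area. Thus $Y$ is conformally a closed surface $\Sigma_1$ minus finitely many points. The complement in $\Sigma_1$ of an open disk containing these points embeds in $\Sigma$, so $\Sigma\simeq\Sigma_1\#\Sigma_2$. If $h_n$ is fixed and $\mu_n$ tends to a Dirac mass, then $r_n\to0$, $Y=\R^2$ and $\Sigma_1=\Sp^2$.

The measures subconverge on compact sets to a measure $\mu$ on $Y$. By the choice of $r_n$, it has no atom of mass greater than $\delta$. Points have zero capacity, so there are functions $\chi\in C_c^\infty(Y)$ of arbitrarily small energy that equal $1$ on $B(x_\infty,2)$. Transplanted to $\Sigma$, they satisfy
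$$\Var_{\mu_n}(\chi)\ge\mu_n(\{\chi=1\})\,\mu_n(\{\chi=0\})\ge\delta(1-\mu(Y))-o(1).$$
Hence $\mu(Y)=1$. For the same reason of capacity, $\lambda_k(\mu)$ can be computed with test functions in $C_c^\infty(Y)$. Transplanting them to $\Sigma$ gives the inequality on eigenvalues.
\end{proof}

\subsection{Proof of Theorems \ref{theo:exist} and \ref{theo:trunc}}

Let $\mu_j$ be as in Theorem \ref{theo:trunc}. Any minimizing sequence for $I(\Sigma,[g_0])$ is an example, since $\zeta_j\le\zeta$. For each fixed $k$ we have $\limsup_j\zeta_k(\mu_j)\le I(\Sigma,[g_0])$. So a weak limit $\mu$ satisfies $\zeta(\mu)\le I(\Sigma,[g_0])$. If $\mu$ is not a Dirac mass, it is a minimizer by Claim \ref{cl:approx}. It is then critical, and smooth by Theorem \ref{theo:reg}. It remains to exclude Dirac masses.

On $\Sp^2$, Hersch's lemma \cite{hersch} provides conformal diffeomorphisms that move the center of mass of $\mu_j$ to the origin. No limit is then a Dirac mass, so $I(\Sp^2)$ is attained by a smooth critical measure. Proposition \ref{prop:sum} applied to this measure gives $I(\Sigma,[g_0])<I(\Sp^2)$ for every other surface and every conformal class. On such a surface, if a subsequence of $\mu_j$ converged to a Dirac mass, Proposition \ref{prop:limit} would give an admissible measure on $\Sp^2$ with $\zeta\le I(\Sigma,[g_0])<I(\Sp^2)$. This contradicts Claim \ref{cl:approx}. Theorem \ref{theo:trunc} and part (1) of Theorem \ref{theo:exist} follow.

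Next, apply Proposition \ref{prop:limit} to a minimizing sequence for $I(\Sigma)$. We obtain $\Sigma\simeq\Sigma_1\#\Sigma_2$ and an admissible measure $\mu$ on $\Sigma_1$ with $\zeta(\mu)\le I(\Sigma)$. By part (1), the limiting conformal class on $\Sigma_1$ contains a smooth minimizer $g$, and $\zeta(g)\le\zeta(\mu)\le I(\Sigma)$. If $\Sigma_2$ were not a sphere, Proposition \ref{prop:sum} would give $I(\Sigma)<\zeta(g)$. So $\Sigma_1\simeq\Sigma$ and $g$ attains $I(\Sigma)$. A last application of Proposition \ref{prop:sum} to $g$ gives $I(\Sigma\#\Sigma')<I(\Sigma)$. \qed

\subsection{Remark: minimal embeddings into infinite-dimensional ellipsoids}

Let $g$ be a smooth critical metric. By \eqref{eq:weyl}, the eigenmap $\Phi:\Sigma\to\mathcal E_\Lambda\subset\ell^2$ of \eqref{eq:Phi} is of class $C^1$. It is an embedding, because the eigenfunctions separate points and tangent vectors.

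Assume now that $g$ attains $I(\Sigma)$. Let $g_t$ be a deformation of $g$ with the same area measure, and let $D_t$ represent its Dirichlet form on $H$. With $T=T_{dv_g}$ we have $\zeta(g_t)=\Tr(T^{1/2}D_t^{-1}T^{1/2})^s$, and \eqref{eq:schatten} gives
$$0=\frac d{dt}\Big|_{t=0}\zeta(g_t)=s\sum_k\lambda_k^{-s-1}\int_\Sigma\dot g(\nabla^g\phi_k,\nabla^g\phi_k)\,dv_g$$
for every trace-free symmetric tensor $\dot g$. So $\Phi$ is conformal as well as harmonic. In this sense, for every $s>1$, every closed surface is minimally embedded in an infinite-dimensional ellipsoid by all the non-constant eigenfunctions of a minimizer of $\zeta$.

\end{document}
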